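\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{TwistingTheorem}{Twisting Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\mult}{\mathrm{mult}}

\begin{document}

\title[On inaudible properties of unbroken drums]{On inaudible properties of unbroken drums -- Orientability, components and singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

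\begin{abstract}
We permute the Fourier modes of a torus bundle to obtain isospectral manifolds that are out of reach of the transplantation method. In every dimension $n\geq4$, this gives two closed connected isospectral manifolds, only one of which is orientable. For $n\geq5$, it answers Herbrich's question whether the Dirichlet spectrum determines orientability, and it shows that the Dirichlet spectrum does not determine the number of components of an orientable manifold. A second construction, based on the hexagonal lattice, gives a closed orbifold with singular points that is isospectral to a closed manifold. These two spaces have five components each. Among connected closed spaces, we find an orbifold and a manifold whose heat expansions agree to all orders.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Kac's question whether one can hear the shape of a drum~\cite{Kac} is of interest even for very coarse features of shape. We consider three of them: orientability, the number of components, and the presence of singular points. Let $M$ be a compact Riemannian manifold with smooth, possibly empty, boundary. We think of $M$ as an unbroken drum, whose head is attached along all of $\partial M$, so that its tones are given by
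\begin{equation}\label{eq:problem}
\begin{array}{rcll}
\Delta\varphi & = & \lambda\varphi & \text{in the interior of }M,\\
\varphi & = & 0 & \text{on }\partial M.
\end{array}
\end{equation}
We write $M\sim\widehat M$ if the eigenvalues of~\eqref{eq:problem} on $M$ and $\widehat M$ agree, with multiplicities. This is equivalent to the equality of the heat traces $Z_M(t)=\sum_j e^{-\lambda_jt}$ and $Z_{\widehat M}(t)$, which add under disjoint unions and multiply under products. Spaces are connected only when we say so, closed means compact without boundary, and $kM$ denotes $k$ disjoint copies of $M$. The components of our orbifolds are quotients of manifolds by finite groups of isometries, and their eigenfunctions are the invariant ones.

Many isospectral pairs, including the planar drums of Gordon, Webb and Wolpert~\cite{GWW}, come from Sunada's method~\cite{Sun} or from Buser's transplantation of eigenfunctions~\cite{Bus}. Herbrich~\cite{Her} characterized transplantability for mixed Dirichlet-Neumann conditions. He deduced that a connected manifold can be Dirichlet isospectral to a disconnected one, and that an orbifold can be Dirichlet isospectral to a manifold. In the first example, the disconnected manifold is necessarily non-orientable. In the second one, both spaces have a boundary and the singular set consists of mirrors.

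B\'erard and Webb~\cite{BW} found Neumann isospectral surfaces with boundary, only one of which is orientable, and Herbrich found such a pair with mixed conditions. Following an observation of Doyle, he showed that transplantable graphs cannot do the same for connected manifolds with Dirichlet conditions, and asked whether the Dirichlet spectrum detects orientability~\cite[Section~6.3]{Her}. For closed manifolds, the question is recorded as open by Miatello and Rossetti~\cite{MR2} and by Richardson and Stanhope~\cite{RS}. Orientability is audible among closed hyperbolic surfaces~\cite{DR}, and it is not determined by the spectrum on $p$-forms for certain $p>0$~\cite{MR1}.

It has also been asked whether a closed orbifold with singular points can be isospectral to a closed manifold; see~\cite{DGGW,RS,GGMRSS}. This is impossible if some isotropy group contains an orientation-reversing element~\cite{DGGW,RS}, so mirrors are of no use here. It is also impossible if the two spaces have a common finite Riemannian cover~\cite{GR}. Examples are known for the spectrum on $p$-forms with $p>0$~\cite{GR,GGMRSS}. On functions, there are isospectral orbifolds with different maximal isotropy orders~\cite{RSW} and isospectral disjoint unions of flat orbifolds~\cite{DR}, but in these pairs both spaces are singular.

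We prove the following. All boundaries in the statement are non-empty, smooth and totally geodesic.

\begin{MainTheorem}\leavevmode
\begin{enumerate}
\item For every $n\geq4$, there are closed connected isospectral $n$-manifolds, exactly one of which is orientable. For every $n\geq5$, there are connected $n$-manifolds with boundary, exactly one of which is orientable, that are both Dirichlet and Neumann isospectral.
\item For every $n\geq5$, there are Dirichlet isospectral orientable $n$-manifolds with boundary that have two and three components, respectively.
\item For every $n\geq6$, there is a closed orientable $n$-orbifold with singular points that is isospectral to a closed manifold. Both spaces have five components.
\item For every $n\geq8$, there is a connected orientable $n$-manifold with boundary that is Dirichlet isospectral to a disconnected orbifold whose singular set is non-empty and contains no mirrors.
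\end{enumerate}
\end{MainTheorem}

To our knowledge, these are the first examples of their kinds. Part~(1) answers both questions on orientability in the stated dimensions. We do not treat closed manifolds of dimension $2$ or $3$, or Dirichlet conditions below dimension $5$. The question on closed orbifolds is usually posed for connected spaces, and part~(3) does \emph{not} settle that version. For connected spaces, we prove only that the heat invariants fail to detect singular points (Proposition~\ref{prop:heat}).

In Section~\ref{sec:twisting}, we introduce the twisting method, in which the finite transplantation matrix is replaced by a permutation of infinitely many Fourier modes. Section~\ref{sec:induced} compares it with Sunada's method. In Section~\ref{sec:generating}, we derive new isospectral pairs from given ones, and Section~\ref{sec:examples} contains the two basic examples. Section~\ref{sec:inaudible} proves the Main Theorem and discusses the following pairs:
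\begin{itemize}
\item Section~\ref{sub:orient}: A compact complex surface that is isospectral to a non-orientable $4$-manifold.
\item Section~\ref{sub:components}: Two orientable drums that together sound like three orientable drums.
\item Section~\ref{sub:singular}: A closed orbifold that sounds like five copies of $SO(4)$.
\item Section~\ref{sub:both}: A connected smooth drum that sounds like a disconnected drum with cone singularities.
\end{itemize}

\section{The twisting method}\label{sec:twisting}

The method applies to torus bundles over the circle. Let $\T^k=\R^k/\Z^k$.

\begin{defn}\label{def:admissible}
A matrix $A\in GL(k,\Z)$ is called admissible if none of its eigenvalues is a root of unity. A compatible family for $A$ is a smooth family $(G_s)_{s\in\R}$ of positive definite symmetric $k\times k$ matrices such that
\begin{equation}\label{eq:compatible}
\det G_s=1\qquad\text{and}\qquad A^{T}G_{s+1}A=G_s\qquad\text{for all }s\in\R.
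\end{equation}
\end{defn}

Compatible families always exist. One joins $G_0=I$ to $G_1=(AA^T)^{-1}$ by a smooth path of positive definite matrices of determinant $1$ that is constant near its ends, and extends it by~\eqref{eq:compatible}.

We fix an admissible matrix and a compatible family, and equip $X=\R\times\T^k$ with the metric $ds^2+dx^{T}G_s\,dx$. By~\eqref{eq:compatible}, both maps
\[
\gamma_{\pm}(s,x)=(s+1,\pm Ax)
\]
are isometries of $X$. They commute, and $\gamma_+^2=\gamma_-^2$.

\begin{defn}\label{def:twist}
The twisted pair associated with $A$ and $(G_s)$ consists of the closed connected Riemannian manifolds $F_+=X/\langle\gamma_+\rangle$ and $F_-=X/\langle\gamma_-\rangle$. We denote their common double cover $X/\langle\gamma_+^2\rangle$ by $F$, and the involutions of $F$ induced by $\gamma_\pm$ by $\iota_\pm$.
\end{defn}

Thus $F_\pm$ is the mapping torus of $\pm A$, the involutions $\iota_\pm$ have no fixed points, and $F_\pm=F/\langle\iota_\pm\rangle$. Admissibility enters only through the following lemma.

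\begin{lem}\label{lem:permutation}
There is a map $\psi\colon\Z^k\to\Z^k$ such that for all $m\in\Z^k$,
\begin{equation}\label{eq:psi}
\psi(m)\in\{m,-m\},\qquad\psi(\psi(m))=m,\qquad\psi(-A^{T}m)=A^{T}\psi(m).
\end{equation}
\end{lem}

\begin{proof}
Let $(j,\varepsilon)\in\Z\times\{\pm1\}$ act on $\Z^k\setminus\{0\}$ by $\varepsilon(A^{T})^j$. If $\varepsilon(A^{T})^jm=m$ for some $m\neq0$, then $A^{2j}$ has the eigenvalue $1$. This forces $j=0$, and then $\varepsilon=1$. Hence the action is free. We choose a point $m_0$ in each orbit and define
\[
\sigma\bigl(\varepsilon(A^{T})^jm_0\bigr)=(-1)^j.
\]
Then $\sigma(-m)=\sigma(m)$ and $\sigma(A^{T}m)=-\sigma(m)$. Let $\psi(0)=0$ and $\psi(m)=\sigma(m)m$ for $m\neq0$. Since $\sigma$ is even, $\psi(\psi(m))=\sigma(m)^2m=m$. Moreover,
\[
\psi(-A^{T}m)=\bigl(-\sigma(m)\bigr)\bigl(-A^{T}m\bigr)=A^{T}\psi(m).\qedhere
\]
\end{proof}

In Herbrich's Transplantation Theorem~\cite[Section~2]{Her}, a finite matrix conjugates one set of gluing instructions into another. The operator $T$ below plays the same role.

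\begin{TwistingTheorem}
For every admissible matrix and every compatible family, there is a unitary operator $T$ on $L^2(F,\C)$ that preserves $C^\infty(F,\C)$, commutes with $\Delta$, and satisfies
\begin{equation}\label{eq:intertwine}
T^2=I\qquad\text{and}\qquad T(\varphi\circ\iota_+)=(T\varphi)\circ\iota_-.
\end{equation}
In particular, $F_+$ and $F_-$ are isospectral.
\end{TwistingTheorem}

\begin{proof}
We expand $\varphi\in C^\infty(X,\C)$ along the fibers,
\[
\varphi(s,x)=\sum_{m\in\Z^k}\varphi_m(s)\,e^{2\pi i\langle m,x\rangle},
\]
and define $T\varphi$ by $(T\varphi)_m=\varphi_{\psi(m)}$, with $\psi$ as in Lemma~\ref{lem:permutation}. Smoothness of $\varphi$ means that the functions $\varphi_m$ and all their derivatives decay faster than any power of $|m|$, locally uniformly in $s$. As $|\psi(m)|=|m|$, the function $T\varphi$ is smooth. Clearly $T^2=I$.

Since $\det G_s=1$, the volume element of $X$ is $ds\,dx$ and
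\[
(\Delta\varphi)_m(s)=-\varphi_m''(s)+4\pi^2\langle m,G_s^{-1}m\rangle\,\varphi_m(s).
\]
The potential in this expression is even in $m$, and $\psi(m)=\pm m$. Hence $T\Delta=\Delta T$.

Next, the Fourier coefficients of $\varphi\circ\gamma_\pm$ are given by
\[
(\varphi\circ\gamma_\pm)_{\pm A^{T}m}(s)=\varphi_m(s+1).
\]
Using~\eqref{eq:psi}, we obtain for every $m\in\Z^k$
\begin{align*}
\bigl(T(\varphi\circ\gamma_+)\bigr)_{-A^{T}m}(s)&=(\varphi\circ\gamma_+)_{A^{T}\psi(m)}(s)=\varphi_{\psi(m)}(s+1)\\
&=(T\varphi)_m(s+1)=\bigl((T\varphi)\circ\gamma_-\bigr)_{-A^{T}m}(s).
\end{align*}
As $-A^{T}$ is a bijection of $\Z^k$, this says that $T(\varphi\circ\gamma_+)=(T\varphi)\circ\gamma_-$.

Applying this identity twice shows that $T$ commutes with composition by $\gamma_+^2=\gamma_-^2$. It therefore acts on $C^\infty(F,\C)$, where it satisfies~\eqref{eq:intertwine}. It preserves
\[
\|\varphi\|_{L^2(F)}^2=\int_0^2\sum_{m\in\Z^k}|\varphi_m(s)|^2\,ds,
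\]
and so extends to a unitary operator. In each eigenspace of $F$, it maps the $\iota_+$-invariant functions bijectively onto the $\iota_-$-invariant ones. These are the eigenfunctions of $F_+$ and $F_-$, respectively.
\end{proof}

Comparing two spectra one Fourier mode at a time is the idea behind the torus method of Gordon and Schueth~\cite{Gor,Sch}. They work with global torus actions, whereas here the monodromy permutes the modes in infinite orbits. For $k=2$, Bolsinov, Dullin and Veselov~\cite{BDV} described the spectrum of a Sol-manifold in terms of these orbits. The additional observation above is that the sign of $A$ can be absorbed along each orbit. For odd $k$, this sign decides orientability.

\section{Twisting and induced representations}\label{sec:induced}

The involutions $\iota_+$ and $\iota_-$ generate a Klein four-group $K$ of isometries of $F$. Since $K$ is abelian, the trivial representations of $\langle\iota_+\rangle$ and $\langle\iota_-\rangle$ induce inequivalent representations of $K$. These differ in the two characters of $K$ that separate $\iota_+$ from $\iota_-$. The Twisting Theorem says that those two characters nevertheless occur equally often in each eigenspace of $F$.

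For odd $k$, no other finite group can explain the isospectrality, because of the following well-known fact.

\begin{prop}\label{prop:sunada}
Let a finite group $G$ act on a closed $n$-manifold $Y$, and let $H$ and $\widehat H$ be subgroups that act freely and satisfy $\mathrm{Ind}_H^G(\boldsymbol1)\simeq\mathrm{Ind}_{\widehat H}^G(\boldsymbol1)$. Then $Y/H$ and $Y/\widehat H$ have the same number of orientable components.
\end{prop}

\begin{proof}
These numbers are the dimensions of the spaces of $H$-invariants and $\widehat H$-invariants in the top cohomology of $Y$ with real coefficients. They agree by Frobenius reciprocity.
\end{proof}

With Dirichlet conditions, the corresponding obstructions are those of~\cite[Sections~6.3 and~6.4]{Her}. There, orientability corresponds to the gluing graph being bipartite once its loops are removed. Two connected transplantable graphs without Neumann loops are bipartite in this sense either both or not at all, and two bipartite ones have equally many components. Parts~(1) and~(2) of the Main Theorem show that neither restriction holds for isospectral manifolds in general.

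\section{Generating methods}\label{sec:generating}

\subsection{Twisted products}\label{sub:products}

Given an isometric involution of a compact manifold $N$, we write $Z_N=Z_N^{\ev}+Z_N^{\od}$, where the summands are the contributions of the even and the odd eigenfunctions. By~\eqref{eq:intertwine}, the functions $Z_F^{\ev}$ and $Z_F^{\od}$ are the same for $\iota_+$ and $\iota_-$, and
\[
Z_{F_+}=Z_{F_-}=Z_F^{\ev}.
\]

\begin{prop}\label{prop:products}
Let $N$ be a compact Riemannian manifold with Dirichlet or with Neumann conditions on its boundary. Let $\tau$ be an isometry of $N$ with $\tau^2=\mathrm{id}$, possibly with fixed points. Then both quotients $(F\times N)/\langle(\iota_\pm,\tau)\rangle$ are manifolds, and both have the heat trace
\[
Z_F^{\ev}Z_N^{\ev}+Z_F^{\od}Z_N^{\od}.
\]
\end{prop}

\begin{proof}
The involutions $(\iota_\pm,\tau)$ act freely because $\iota_\pm$ do. The space $L^2(F\times N)$ has a basis of products of eigenfunctions, each of which is even or odd. Such a product is invariant precisely if its factors have the same parity.
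\end{proof}

\subsection{Powers of a transplantable pair}\label{sub:powers}

This subsection uses only ordinary transplantation and is needed only for part~(4) of the Main Theorem.

Let $S$ be a compact connected oriented surface whose metric is a product near the boundary. Its boundary circles $\partial^cS$ are labeled by colors $c$. As in~\cite{Her}, we describe a surface made of $V$ copies of $S$ by symmetric signed permutation matrices $B^c$ of size $V\times V$. An off-diagonal entry $B^c_{ij}=1$ means that the copies $i$ and $j$ are glued along $\partial^cS$ by the identity. A diagonal entry $B^c_{ii}=-1$ means that this circle of copy $i$ belongs to the boundary. No other non-zero entries are allowed.

The result is a smooth surface with geodesic boundary. Its Dirichlet Laplacian belongs to the quadratic form $\int_S|d\varphi|^2$ on
\[
\{\varphi\in H^1(S,\R^V)\mid B^c\varphi=\varphi\text{ on }\partial^cS\text{ for all }c\}.
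\]
Consequently, two families of matrices that are simultaneously conjugate by an orthogonal matrix give Dirichlet isospectral surfaces. This is the sufficiency part of the Transplantation Theorem of~\cite{Her}.

\begin{prop}\label{prop:power}
There are compact surfaces $\Sigma$, $\Sigma_0$ and $\Sigma_1$ with non-empty geodesic boundaries such that $\Sigma$ is connected and orientable and $\Sigma\sim5\Sigma_0\sqcup\Sigma_1$.
\end{prop}

\begin{proof}
For a two-element subset $E=\{i,j\}$ of $\{1,2,3,4\}$, let $v_E=e_i+e_j\in\R^4$ and $B_E=v_Ev_E^{T}-I$. This matrix glues $i$ to $j$ and imposes Dirichlet conditions on the other two copies. Let $J$ be the $4\times4$ matrix of ones. Then $U=\frac12J-I$ is orthogonal and $Uv_E=v_{E'}$, where $E'$ is the complement of $E$. Thus $UB_EU^{-1}=B_{E'}$. Up to the order of its rows, $U$ is the matrix used in~\cite[Section~6.4]{Her}.

For $c=1,2,3$, the sets $\{c,4\}$ are the edges of a star. Their complements are the edges of the triangle on $\{1,2,3\}$, with $4$ as an isolated vertex. We now take fifth Cartesian powers of both graphs, as in~\cite[Section~5.2]{Her}. For $l\in\Z/5\Z$, let $B^{(l,c)}$ act on $(\R^4)^{\otimes5}$ as $B_{\{c,4\}}$ in the $l$th factor and as the identity in the others. Define $\widehat B^{(l,c)}$ in the same way from $B_{\{c,4\}'}$. The two families are conjugate by $U^{\otimes5}$.

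Let $S$ be a sphere with $15$ holes $\partial^{(l,c)}S$, with a metric as above that admits a rotation taking $\partial^{(l,c)}S$ to $\partial^{(l+1,c)}S$. The first family gives a surface $\Sigma$. Its graph is a Cartesian product of trees, hence connected and bipartite. Orienting the copies of $S$ in the two vertex classes oppositely gives an orientation of $\Sigma$.

The second graph has one component for each subset of $\Z/5\Z$, namely the set of coordinates that lie in the triangle. The rotation of $S$ shows that the five one-element subsets give copies of the same surface $\Sigma_0$. We let $\Sigma_1$ be the union of the remaining components. Every vertex of the second graph has a Dirichlet loop, as does every vertex of the first graph that has a leaf among its coordinates, so the boundaries are non-empty.
\end{proof}

\section{Examples of isospectral pairs}\label{sec:examples}

\subsection{An Inoue surface and its twist}\label{sub:inoue}

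The matrix
\begin{equation}\label{eq:matrix}
A=\begin{pmatrix}0&0&1\\1&0&1\\0&1&0\end{pmatrix}\in SL(3,\Z)
\end{equation}
has the characteristic polynomial $z^3-z-1$, whose discriminant is $-23$. Hence $A$ has one real eigenvalue $\alpha$ and two non-real eigenvalues $\beta,\overline\beta$. The polynomial is negative at $1$, so $\alpha>1$ and $|\beta|^2=\alpha^{-1}<1$. Thus $A$ is admissible.

We choose volume-preserving linear coordinates $(u,w)\in\R\times\C$ on $\R^3$ in which $A(u,w)=(\alpha u,\beta w)$. The metric
\begin{equation}\label{eq:metric}
ds^2+\alpha^{-2s}du^2+\alpha^{s}|dw|^2
\end{equation}
then comes from a compatible family. On $\R\times\R\times\C$, it is invariant under translations in $(u,w)$ and under the maps $(s,u,w)\mapsto(s+c,\alpha^cu,\alpha^{-c/2}w)$. The resulting $4$-manifolds $F_+$ and $F_-$ are therefore locally homogeneous.

In the coordinates $u+i\alpha^s$ and $w$, the universal cover of $F_+$ is the product of the upper half-plane with $\C$, and all deck transformations are holomorphic. So $F_+$ is a compact complex surface. It is one of the surfaces introduced by Inoue~\cite{Ino}.

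\subsection{Quotients of products of spheres}\label{sub:spheres}

The next example does not use twisting. Let $S^d(\rho)$ be the round sphere of radius $\rho$, and let $r$ be the rotation by $\pi$ in the first two coordinates. We consider the closed connected orientable $6$-manifolds
\[
P=\bigl(S^5(1)\times S^1(1/\sqrt3)\bigr)/\pm,\qquad Q=\bigl(S^3(1)\times S^3(1/\sqrt3)\bigr)/\pm,
\]
where $\pm$ stands for the simultaneous antipodal map of both factors. Note that $Q$ is $SO(4)$ with a bi-invariant metric. The involutions $(r,\mathrm{id})$ of $P$ and $(r,r)$ of $Q$ preserve orientation, and their fixed point sets are non-empty of codimension $2$ and $4$, respectively. We obtain orientable orbifolds with singular points,
\[
P'=P/\langle(r,\mathrm{id})\rangle\qquad\text{and}\qquad Q'=Q/\langle(r,r)\rangle.
\]

The eigenspaces of the unit sphere $S^d$ are the spaces $\mathcal H_j$ of harmonic polynomials of degree $j$. The eigenvalue on $\mathcal H_j$ is $j(j+d-1)$, and the antipodal map acts by $(-1)^j$. Since the polynomials of degree $j$ are the direct sum of $\mathcal H_j$ and $|x|^2$ times those of degree $j-2$, every $g\in O(d+1)$ satisfies
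\[
\sum_{j\geq0}\Tr(g|\mathcal H_j)\,z^j=\frac{1-z^2}{\det(I-zg)}.
\]
For $g=r$, the right-hand side is $(1-z^2)^{-1}$ if $d=3$, and $(1-z)^{-2}(1-z^2)^{-1}$ if $d=5$. This gives Table~\ref{tab:traces}, where $\delta(a)=1$ for odd $a$ and $\delta(a)=0$ for even $a$.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c}
Sphere & Parameter & Eigenvalue & $\dim\mathcal H_j$ & $\Tr(r|\mathcal H_j)$\\
\hline
$S^3$ & $a=j+1$ & $a^2-1$ & $a^2$ & $\delta(a)$\\
$S^5$ & $a=j+2$ & $a^2-4$ & $(a^4-a^2)/12$ & $(a^2-\delta(a))/4$
\end{tabular}
\medskip
\caption{Eigenspaces of the unit spheres.}\label{tab:traces}
\end{table}

\begin{thm}\label{thm:five}
We have $2P\sqcup2P'\sqcup Q'\sim5Q$.
\end{thm}

\begin{proof}
The eigenspaces of $P$ are sums of the spaces $\mathcal H_{a-2}\otimes e^{ib\theta}$ with $a\geq2$, $b\in\Z$ and $a\equiv b\pmod2$. Such a space has the eigenvalue $(a^2-4)+3b^2$. The eigenspaces of $Q$ are sums of the spaces $\mathcal H_{a-1}\otimes\mathcal H_{b-1}$ with $a,b\geq1$ and $a\equiv b\pmod2$. Here the eigenvalue is $(a^2-1)+3(b^2-1)$. In both cases, it equals $a^2+3b^2-4$. We fix $\lambda\geq0$ and let
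\[
L_\lambda=\{(a,b)\in\Z^2\mid a\equiv b\ (\mathrm{mod}\ 2),\ a^2+3b^2=\lambda+4\}.
\]

The dimensions and traces in Table~\ref{tab:traces} are even functions of $a$. They vanish at $a=0$, and those for $S^5$ also vanish at $a=\pm1$. We may therefore sum over all of $L_\lambda$, provided we divide by $2$ for $P$ and by $4$ for $Q$. The space fixed by an involution has dimension equal to the average of its trace and the total dimension, and $\delta(a)\delta(b)=\delta(a)$ on $L_\lambda$. Thus the multiplicities of $\lambda$ are
\begin{align*}
\mult_P&=\sum_{L_\lambda}\frac{a^4-a^2}{24},&\mult_{P'}&=\sum_{L_\lambda}\left(\frac{a^4-a^2}{48}+\frac{a^2-\delta(a)}{16}\right),\\
\mult_Q&=\sum_{L_\lambda}\frac{a^2b^2}{4},&\mult_{Q'}&=\sum_{L_\lambda}\frac{a^2b^2+\delta(a)}{8}.
\end{align*}
In the combination we need, the multiples of $a^2$ and of $\delta(a)$ cancel:
\begin{equation}\label{eq:difference}
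2\,\mult_P+2\,\mult_{P'}+\mult_{Q'}-5\,\mult_Q=\frac18\sum_{L_\lambda}(a^4-9a^2b^2).
\end{equation}

We identify $(a,b)$ with $\zeta=a+i\sqrt3\,b$. Then $|\zeta|^2=\lambda+4$ on $L_\lambda$, and
\[
a^4-9a^2b^2=\tfrac12\,\mathrm{Re}\bigl(\zeta^4+|\zeta|^2\zeta^2\bigr).
\]
Multiplication by $e^{i\pi/3}$ sends $(a,b)$ to $\bigl(\frac{a-3b}2,\frac{a+b}2\bigr)$. These are integers with the even difference $2b$, so this rotation permutes $L_\lambda$. It multiplies $\sum_{L_\lambda}\zeta^2$ by $e^{2\pi i/3}$ and $\sum_{L_\lambda}\zeta^4$ by $e^{4\pi i/3}$. Hence both sums vanish, and so does~\eqref{eq:difference}.
\end{proof}

The last step is the classical fact that the shells of the hexagonal lattice are spherical $5$-designs; see~\cite{Ven} for the general theory. The use of linear relations between the spectra of several orbifolds follows Doyle and Rossetti~\cite{DR}, whose components are quotients of a common flat torus. Table~\ref{tab:multiplicities} illustrates the theorem.

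\begin{table}[ht]
\centering
\begin{tabular}{c|cccc|c}
$\lambda$ & $P$ & $P'$ & $Q'$ & $Q$ & $2P\sqcup2P'\sqcup Q'$\\
\hline
$0$ & $1$ & $1$ & $1$ & $1$ & $5$\\
$8$ & $12$ & $8$ & $5$ & $9$ & $45$\\
$12$ & $22$ & $14$ & $8$ & $16$ & $80$\\
$24$ & $140$ & $80$ & $50$ & $98$ & $490$
\end{tabular}
\medskip
\caption{Multiplicities of the first four eigenvalues.}\label{tab:multiplicities}
\end{table}

\section{Inaudible properties}\label{sec:inaudible}

From now on, $F$ and $F_\pm$ are the $4$-manifolds of Section~\ref{sub:inoue}. We prove each part of the Main Theorem in the lowest dimension stated. The higher dimensions follow by taking products with a flat torus.

\subsection{One cannot hear whether a closed manifold is orientable}\label{sub:orient}

With respect to the volume form $ds\wedge dx_1\wedge dx_2\wedge dx_3$ on $X$, the Jacobian of $\gamma_\pm$ is
\[
\det(\pm A)=(\pm1)^3\det A=\pm1.
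\]
Hence $F_+$ is orientable and $F_-$ is not. Both are closed and connected, and they are isospectral by the Twisting Theorem. Proposition~\ref{prop:products} with $N=[0,1]$ and $\tau=\mathrm{id}$ shows that $F_+\times[0,1]$ and $F_-\times[0,1]$ are Dirichlet and Neumann isospectral. This proves part~(1).

The manifolds $F_+$ and $F_-$ are locally isometric, are locally homogeneous, and share a double cover. The first one is a complex surface, while the second one does not even carry an almost complex structure. The metric~\eqref{eq:metric} plays no special role for isospectrality. Any compatible family may be used, and so may any admissible matrix of odd size.

\subsection{One cannot hear how many pieces an orientable drum has}\label{sub:components}

Let $\tau(y)=-y$ on $N=[-1,1]$, with Dirichlet conditions. The odd and even parts of the heat trace of $N$ are
\[
D=\sum_{j\geq1}e^{-\pi^2j^2t}\qquad\text{and}\qquad E=\sum_{j\geq0}e^{-\pi^2(j+1/2)^2t},
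\]
and $D$ is also the heat trace of $[0,1]$. Let
\[
W=(F\times[-1,1])/\langle(\iota_-,\tau)\rangle.
\]
Both $\iota_-$ and $\tau$ reverse orientation, so $W$ is orientable. Proposition~\ref{prop:products} gives
\begin{align*}
Z_{F\times[0,1]}&=(Z_F^{\ev}+Z_F^{\od})\,D,&Z_W&=Z_F^{\ev}E+Z_F^{\od}D,\\
Z_{F_+\times[-1,1]}&=Z_F^{\ev}\,(D+E),&Z_{F_+\times[0,1]}&=Z_F^{\ev}D.
\end{align*}
Therefore
\begin{equation}\label{eq:twothree}
(F\times[0,1])\sqcup(F_+\times[-1,1])\ \sim\ W\sqcup2(F_+\times[0,1]).
\end{equation}
All five pieces are connected, orientable and have totally geodesic boundary. This proves part~(2).

If $W$ is formed with $\iota_+$ instead of $\iota_-$, then~\eqref{eq:twothree} is an ordinary transplantation coming from the Klein four-group, and $W$ is non-orientable. The twist removes this defect without changing the spectrum. We do not know whether a connected orientable manifold can be Dirichlet isospectral to a disconnected orientable one.

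\subsection{One cannot hear whether a closed orbifold is singular}\label{sub:singular}

By Theorem~\ref{thm:five}, the closed orientable orbifold
\[
\Orb=2P\sqcup2P'\sqcup Q'
\]
is isospectral to the closed manifold $5Q$. Its singular strata have codimensions $2$ and $4$ and isotropy groups of order $2$. This proves part~(3).

The example is consistent with the obstructions recalled in Section~\ref{sec:intro}. The isotropy groups preserve orientation, and $P$ and $Q$ are not locally isometric. In fact, $P$ and $Q$ have scalar curvatures $20$ and $24$, and their volumes are in the ratio $3:2$. The total scalar curvature of $\Orb$ is thus only $17/20$ of that of $5Q$. In the heat expansion, the strata of codimension $2$ make up the difference.

For connected spaces, we can achieve such a compensation to all orders in $t$, though we have not found an isospectral pair.

\begin{prop}\label{prop:heat}
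There are a closed connected orbifold $\mathcal R$ with singular points and a closed connected manifold $M$, both of dimension $13$, such that $Z_{\mathcal R}(t)-Z_M(t)=O(t^l)$ for every $l$ as $t\to0$.
\end{prop}

\begin{proof}
Let $\R P^5$ have curvature $18$, and let
\[
\mathcal R_0=(\R P^5\times S^3(1))/\langle(r,r)\rangle,\qquad M=S^5(1/3)\times S^5(1/3)\times S^3(1).
\]
The involution $(r,r)$ has fixed points, so $\mathcal R_0$ is singular. By Table~\ref{tab:traces},
\[
Z_{\mathcal R_0}(t)=\frac{e^{73t}}{8}\sum_{a\in2\Z}\ \sum_{b\in\Z}\left(\frac{a^4-a^2}{12}\,b^2+\frac{a^2}4\,\delta(b)\right)e^{-(18a^2+b^2)t}.
\]
By Poisson summation, the sum of a polynomial times $e^{-\kappa tx^2}$ over an arithmetic progression equals the corresponding integral divided by the step length, up to an error that is $O(t^l)$ for every $l$. We may therefore replace $\delta(b)$ by $\frac12$ and the sums by multiples of integrals. The normalized Gaussian $e^{-\kappa tx^2}$ has the second moment $1/(2\kappa t)$ and the fourth moment $3/(4\kappa^2t^2)$. With $\kappa=18$, the bracket thus has the mean
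\[
\frac{1-\frac23\kappa t}{16\kappa^2t^2}\cdot\frac1{2t}+\frac1{8\kappa t}\cdot\frac12=\frac{1-12t+36t^2}{32\kappa^2t^3}.
\]
Up to errors of the above size, we obtain
\[
Z_{\mathcal R_0}(t)=c_1\,e^{73t}\,t^{-4}(1-6t)^2
\]
for some $c_1>0$. The same computation gives $c_2\,e^{36t}t^{-5/2}(1-6t)$ for $S^5(1/3)$ and $c_3\,e^{t}t^{-3/2}$ for $S^3(1)$, with $c_2,c_3>0$. Hence, up to such errors,
\[
Z_M(t)=c_2^2c_3\,e^{73t}\,t^{-13/2}(1-6t)^2.
\]
A flat $5$-torus of volume $v$ contributes the factor $v(4\pi t)^{-5/2}$. We let $\mathcal R$ be the product of $\mathcal R_0$ with such a torus and choose $v$ so that the constants agree.
\end{proof}

If singular points are audible among closed connected orbifolds, then this cannot be proved from the heat invariants alone. By Theorem~\ref{thm:five}, any proof must also make use of connectedness.

\subsection{One cannot hear whether a drum is connected and smooth}\label{sub:both}

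Let $\Sigma$, $\Sigma_0$ and $\Sigma_1$ be as in Proposition~\ref{prop:power}. Together with Theorem~\ref{thm:five}, it gives
\[
\Sigma\times Q\ \sim\ (\Sigma_0\times5Q)\sqcup(\Sigma_1\times Q)\ \sim\ (\Sigma_0\times\Orb)\sqcup(\Sigma_1\times Q).
\]
The space on the left is a connected orientable $8$-manifold with totally geodesic boundary. The space on the right is a disconnected orbifold whose singular strata have codimensions $2$ and $4$. This proves part~(4) and completes the proof of the Main Theorem. The pair exhibits both of Herbrich's phenomena at once, and its singular set does not arise from reinterpreting a Neumann boundary as a mirror.

\begin{thebibliography}{GGMRSS}

\bibitem[BW]{BW} P.~B\'erard and D.~L. Webb, \emph{One can't hear orientability of surfaces}, Math. Z. \textbf{300} (2022), arXiv:2008.12498. Announced in C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995).

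\bibitem[BDV]{BDV} A.~V. Bolsinov, H.~R. Dullin and A.~P. Veselov, \emph{Spectra of Sol-manifolds: arithmetic and quantum monodromy}, Comm. Math. Phys. \textbf{264} (2006), arXiv:math-ph/0503046.

\bibitem[Bus]{Bus} P.~Buser, \emph{Isospectral Riemann surfaces}, Ann. Inst. Fourier \textbf{36} (1986).

\bibitem[DR]{DR} P.~G. Doyle and J.~P. Rossetti, \emph{Isospectral hyperbolic surfaces have matching geodesics}, New York J. Math. \textbf{14} (2008), arXiv:math/0605765.

\bibitem[DGGW]{DGGW} E.~B. Dryden, C.~S. Gordon, S.~J. Greenwald and D.~L. Webb, \emph{Asymptotic expansion of the heat kernel for orbifolds}, Michigan Math. J. \textbf{56} (2008), arXiv:0805.3148.

\bibitem[GGMRSS]{GGMRSS} K.~Gittins, C.~Gordon, I.~Membrillo Solis, J.~P. Rossetti, M.~Sandoval and E.~Stanhope, \emph{Do the Hodge spectra distinguish orbifolds from manifolds? Part 2}, arXiv:2311.00337.

\bibitem[Gor]{Gor} C.~S. Gordon, \emph{Isospectral closed Riemannian manifolds which are not locally isometric, II}, Contemp. Math. \textbf{173} (1994).

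\bibitem[GR]{GR} C.~S. Gordon and J.~P. Rossetti, \emph{Boundary volume and length spectra of Riemannian manifolds: what the middle degree Hodge spectrum doesn't reveal}, Ann. Inst. Fourier \textbf{53} (2003), arXiv:math/0111016; corrigendum (2021).

\bibitem[GWW]{GWW} C.~Gordon, D.~Webb and S.~Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. \textbf{110} (1992).

\bibitem[Her]{Her} P.~Herbrich, \emph{On inaudible properties of broken drums -- Isospectrality with mixed Dirichlet-Neumann boundary conditions}, arXiv:1111.6789.

\bibitem[Ino]{Ino} M.~Inoue, \emph{On surfaces of class $\mathrm{VII}_0$}, Invent. Math. \textbf{24} (1974).

\bibitem[Kac]{Kac} M.~Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly \textbf{73} (1966).

\bibitem[MR1]{MR1} R.~J. Miatello and J.~P. Rossetti, \emph{Flat manifolds isospectral on $p$-forms}, J. Geom. Anal. \textbf{11} (2001).

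\bibitem[MR2]{MR2} R.~J. Miatello and J.~P. Rossetti, \emph{Length spectra and $p$-spectra of compact flat manifolds}, J. Geom. Anal. \textbf{13} (2003), arXiv:math/0110325.

\bibitem[RS]{RS} S.~Richardson and E.~Stanhope, \emph{You can hear the local orientability of an orbifold}, Differential Geom. Appl. \textbf{68} (2020), arXiv:1910.03224.

\bibitem[RSW]{RSW} J.~P. Rossetti, D.~Schueth and M.~Weilandt, \emph{Isospectral orbifolds with different maximal isotropy orders}, Ann. Global Anal. Geom. \textbf{34} (2008).

\bibitem[Sch]{Sch} D.~Schueth, \emph{Isospectral manifolds with different local geometries}, J. Reine Angew. Math. \textbf{534} (2001), arXiv:math/0102123.

\bibitem[Sun]{Sun} T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. \textbf{121} (1985).

\bibitem[Ven]{Ven} B.~Venkov, \emph{R\'eseaux et designs sph\'eriques}, in: R\'eseaux euclidiens, designs sph\'eriques et formes modulaires, Monogr. Enseign. Math. \textbf{37}, Geneva, 2001.

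\end{thebibliography}

\end{document}
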